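\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,thm-restate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{observation}[thm]{Observation}
\newenvironment{claimth}{\par\smallskip\noindent\underline{Claim:}\space}{\par}
\newenvironment{claimproof}{\par\noindent\underline{Proof:}\space}{\hfill$\blacksquare$\par\smallskip}
\setlist[enumerate]{itemsep=0em}

\title{Disjoint paths in graphs labeled by a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every finite group $\Gamma$, abelian or not, and every integer $k$, we give a polynomial-time algorithm for finding $k$ disjoint paths with prescribed ends and prescribed labels in a $\Gamma$-labeled graph. The degree of the polynomial depends on neither $\Gamma$ nor $k$. The main step is a unique linkage theorem for group-labeled graphs.
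\end{abstract}

\section{Introduction}

This paper concerns the \emph{$(\Gamma,k)$-disjoint paths problem}, where $\Gamma$ is a finite group and $k$ is a positive integer. The input is an undirected graph whose oriented edges are labeled by $\Gamma$, distinct vertices $s_1,t_1,\dots,s_k,t_k$ called \emph{terminals}, and elements $g_1,\dots,g_k\in\Gamma$. The task is to find vertex-disjoint paths $P_1,\dots,P_k$ such that $P_i$ runs from $s_i$ to $t_i$ and the product of the labels along $P_i$ is $g_i$, or to report that there are none.

Robertson and Seymour~\cite{GM13} solved the problem in polynomial time for the trivial group. Huynh~\cite{HuynhThesis} extended their theorem to finite abelian groups, and has recently given a proof through a reduction to unbreakable graphs~\cite{Huynh26}. Kawarabayashi, Reed and Wollan~\cite{KRW} treated parity constraints. Liu and Yoo~\cite{LiuYoo} treated finite abelian groups in a different model, where the label of an edge does not depend on the direction of travel. For non-abelian groups, Kawase, Kobayashi and Yamaguchi~\cite{KKY} can find a single path whose label avoids two given elements. As far as we know, finding a path with a \emph{given} label in a general finite group has remained open even for $k=1$. We settle the problem for all finite groups and all $k$. Finiteness is needed, as over $\mathbb Z$ the case $k=1$ contains the Hamiltonian path problem.

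Our starting point is a method of Eleftheriadis, McCarty, McFarland, Protopapas and Wollan~\cite{Full}, which builds on~\cite{MMW}. To find full immersions in Eulerian graphs, they maintain a universal structure labeled in a subgroup $\Lambda$. They pack many circuits with label outside $\Lambda$, and choose the packing to agree with the structure as much as possible. It then damages only a small part of the structure, and the two combine into a universal structure for a larger subgroup. Nothing in this argument needs commutativity. We carry it out for clique minors, which disposes of graphs with a large clique minor. For the remaining graphs we reduce the question to one about chord diagrams, and answer it with Higman's lemma.

Graphs are finite and may have parallel edges. Loops are of no use to a path, and we discard them when they arise. A \emph{separation} of $G$ is a pair $(U,W)$ with $U\cup W=V(G)$ and no edge between $U\setminus W$ and $W\setminus U$. Its \emph{order} is $|U\cap W|$.

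\subsection{Group-labeled graphs}

Each edge has two orientations. A \emph{$\Gamma$-labeling} assigns an element of $\Gamma$ to each oriented edge, so that the two orientations of an edge receive inverse elements. The \emph{label} of a walk is the product, in order, of the labels of its oriented edges. To \emph{shift} by $\alpha$ at a vertex $x$, we multiply the labels of edges leaving $x$ by $\alpha$ on the left, and those of edges entering $x$ by $\alpha^{-1}$ on the right. This changes the label of a path only if $x$ is one of its ends. We may therefore shift freely, adjusting the prescribed labels as we go. By shifting, any forest can be given the label $1$ on every edge.

If $H$ is connected, the labels of the closed walks at a vertex form a subgroup. Its order $\eta(H)$ does not depend on the vertex and is invariant under shifting. Once a spanning tree is labeled $1$, this subgroup is generated by the edge labels.

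\begin{lemma}\label{lem:ear}
Let $z$ be a vertex of a $2$-connected $\Gamma$-labeled graph, and let $\Lambda$ be a subgroup of $\Gamma$. If every cycle through $z$, read from $z$, has label in $\Lambda$, then after shifting at vertices other than $z$, every edge has label in $\Lambda$.
\end{lemma}
\begin{proof}
Take an ear decomposition starting with a cycle through $z$, and shift so that the edges of this cycle have labels in $\Lambda$. Each later ear lies on a cycle through $z$ whose other edges belong to earlier ears. So the ear has label in $\Lambda$, and we shift at its internal vertices.
\end{proof}

\subsection{Linkages}

A \emph{linkage} is a set of vertex-disjoint paths, each with a direction. Paths with one vertex are allowed. Two linkages are \emph{equivalent} if their paths have the same ends and the same labels. A linkage $L$ is \emph{vital} in $G$ if it contains every vertex of $G$ and no other linkage is equivalent to it. We call the edges outside a vital linkage \emph{rungs}.

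\begin{observation}\label{obs:vital}
A vital linkage $L$ remains vital after shifting, deleting a rung, or contracting an edge of $L$ with label $1$. Every linkage $L'$ consisting of subpaths of $L$ is vital in $G[V(L')]$.
\end{observation}

Our main tool is the following theorem. For the trivial group it is the unique linkage theorem of Robertson and Seymour~\cite{GM21}.

\begin{restatable}{thm}{uniqueLinkage}\label{thm:vital}
For every finite group $\Gamma$ and integer $k$ there is an integer $f(\Gamma,k)$ such that every $\Gamma$-labeled graph with a vital linkage of at most $k$ paths has tree-width at most $f(\Gamma,k)$.
\end{restatable}

\subsection{The algorithm}

We can now state the main result.

\begin{restatable}{thm}{mainAlgorithm}\label{thm:main}
There is an absolute constant $d$ such that, for every finite group $\Gamma$ and every $k$, the $(\Gamma,k)$-disjoint paths problem can be solved in time $O\bigl((|V(G)|+|E(G)|)^d\bigr)$.
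\end{restatable}

The algorithm and the hidden constant depend on $\Gamma$ and $k$, and we give no bound on that constant. Thus the problem is fixed-parameter tractable in the non-uniform sense. Until the proof of the corollary below, ``polynomial time'' always refers to an absolute exponent.

A \emph{minor} of a $\Gamma$-labeled graph is obtained by shifting, deleting vertices and edges, and contracting edges labeled $1$. An \emph{immersion} maps vertices injectively to vertices, and edges to edge-disjoint trails with the corresponding ends and, after shifting, the same labels.

\begin{corollary}\label{cor:minor}
For every finite group $\Gamma$ and every fixed $\Gamma$-labeled graph $H$, one can decide in polynomial time whether a $\Gamma$-labeled graph contains $H$ as a minor, and whether it contains $H$ as an immersion.
\end{corollary}

\subsection{Outline}

Section~\ref{sec:clique} treats clique minors. Section~\ref{sec:chords} proves a rerouting theorem for labeled chord diagrams. In Section~\ref{sec:vital} we show that a vital linkage of large tree-width must run straight through a large grid. The rest of the linkage is then a chord diagram, and Theorem~\ref{thm:vital} follows. Section~\ref{sec:algorithm} uses Theorem~\ref{thm:vital} to find an irrelevant vertex in a flat wall, and completes the proof of Theorem~\ref{thm:main}. The finite group $\Gamma$ is fixed throughout, and all constants may depend on it.

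\section{Growing a subgroup on a clique minor}\label{sec:clique}

Let $\Lambda$ be a subgroup of $\Gamma$. A \emph{$\Lambda$-clique} of order $n$ consists of $n$ disjoint trees, with all their edges labeled $1$, such that for any two trees $T,T'$ and any $g\in\Lambda$ there is an edge from $T$ to $T'$ with label $g$. If $n\ge3$, all these connecting edges lie in one block, the \emph{block of the clique}. Intersecting the trees with this block gives a $\Lambda$-clique inside it.

The aim of this section is the following theorem. Geelen and Gerards~\cite{GG} proved a result of this kind for abelian groups.

\begin{restatable}{thm}{cliqueTheorem}\label{thm:clique}
For every function $F\colon\mathbb N\to\mathbb N$ there are integers $t$ and $c$ with the following property. Given a model of $K_t$ in a $\Gamma$-labeled graph $G$, one can find in polynomial time a set $X$ of at most $c$ vertices, a subgroup $\Lambda$, a shifting, and a $\Lambda$-clique in $G-X$ of order at least $F(|X|)$ whose block in $G-X$ has all its labels in $\Lambda$. Each tree of the clique contains a branch set of the given model.
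\end{restatable}

An \emph{$A$-path} is a path with two distinct ends in $A$ and no other vertex in $A$. The next theorem follows from Pap's min-max theorem and algorithm for non-returning paths, with $\Gamma$ acting on the cosets of $\Lambda$. The existence statement for $\Lambda=\{1\}$ is due to Chudnovsky et al.~\cite{CGGGLS}.

\begin{thm}[\cite{Pap1,Pap2}]\label{thm:pap}
Given a $\Gamma$-labeled graph, a vertex set $A$, a subgroup $\Lambda$ and an integer $m\ge1$, one can find in polynomial time either $m$ disjoint $A$-paths with labels outside $\Lambda$, or at most $2m-2$ vertices meeting all such paths.
\end{thm}

The following lemma is our counterpart of the uncrossing step in~\cite{Full}.

\begin{lemma}\label{lem:grow}
Let $n\ge 1$ and $m=4|\Gamma|^3n^2$. Given a $\Lambda$-clique of order at least $20m$ in $G$, one can find in polynomial time one of the following, after shifting.
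\begin{enumerate}
\item A set $X$ of at most $2m$ vertices such that the trees avoiding $X$ form a $\Lambda$-clique whose block in $G-X$ has all its labels in $\Lambda$.
\item A $\Lambda'$-clique of order $n$ with $\Lambda'\supsetneq\Lambda$, each tree of which contains a given tree.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an edge labeled $1$ between every two trees. In each tree $T$, choose a vertex $a_T$ such that no component of $T-a_T$ is incident with more than half of the fixed edges at $T$. Apply Theorem~\ref{thm:pap} to the set $A$ of these vertices.

Suppose that we obtain a hitting set $X$. Add to $G-X$ a vertex $z$, joined by an edge labeled $1$ to $a_T$ for each tree $T$ avoiding $X$. Every cycle through $z$ has label in $\Lambda$, and the block containing $z$ includes the block of the clique. Apply Lemma~\ref{lem:ear} to it. Each vertex of the clique in this block is joined to $z$ within the block by a path labeled $1$. It was therefore shifted by an element of $\Lambda$. Undoing these shifts gives the first outcome.

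Otherwise we have $m$ disjoint $A$-paths with labels outside $\Lambda$. Suppose that they meet a tree $T$ although none ends at $a_T$. Let $P$ be a path of $T$ from $a_T$ to a first vertex $u$ on one of the paths, and split that path at $u$ as $Q_1Q_2$. One of $Q_1P^{-1}$ and $PQ_2$ has label outside $\Lambda$. Substituting it for $Q_1Q_2$ reduces the number of edges used outside the trees. Repeating this, we may assume that the paths meet only the $2m$ trees containing their ends.

For each of these trees $T$ choose two \emph{links}. A link starts at $a_T$, runs through $T$, and ends with a fixed edge into a tree that the paths do not meet. By the choice of $a_T$, we can choose greedily so that the two links share only $a_T$ and all $4m$ links end in different trees. Let $A'$ be the set of their last vertices.

For each of the $m$ paths $Q$, let $H_Q$ be the union of $Q$ with the four links at its ends. Adding a vertex adjacent to the last vertices of these links makes $H_Q$ $2$-connected. By Lemma~\ref{lem:ear}, $H_Q$ contains an $A'$-path with label outside $\Lambda$. No vertex belongs to more than two graphs $H_Q$, so at least $m/2$ vertices are needed to meet all these $A'$-paths. By Theorem~\ref{thm:pap}, the union of the $H_Q$ contains $m/4$ disjoint such paths. At least $|\Gamma|^2n^2$ of them have the same label $g$. Call these \emph{handles}.

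Let $\Lambda'=\langle\Lambda,g\rangle$, and choose $n$ trees disjoint from all the $H_Q$. Each element of $\Lambda'$ has the form $\lambda_0g\lambda_1\cdots g\lambda_q$ with $q\le|\Gamma|$ and $\lambda_i\in\Lambda$. Between two chosen trees, we obtain a path with this label by joining $q$ handles through the trees at their ends, using edges labeled $\lambda_0,\dots,\lambda_q$. There are enough handles to do so disjointly for every pair of trees and every element. Add the interior of each path to the tree where it starts, and shift. This gives the second outcome.
\end{proof}

\cliqueTheorem*

\begin{proof}
We may assume that $F$ is nondecreasing and at least $3$. Put $n_0=F(0)$, $m_i=4|\Gamma|^3n_{i-1}^2$ and $n_i=20m_i+F(2m_i)$. Let $\ell=\lfloor\log_2|\Gamma|\rfloor$.

Shift so that spanning trees of the branch sets are labeled $1$. If $t$ is large, Ramsey's theorem gives two disjoint families of $n_\ell$ trees and an element $g$ such that each tree of the first family sends an edge labeled $g$ to each tree of the second. Shift the second family so that these edges have label $1$, and merge the trees in pairs. This is a $\{1\}$-clique of order $n_\ell$.

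Now apply Lemma~\ref{lem:grow} with $n=n_{\ell-1},\dots,n_0$ in turn. Its first outcome proves the theorem. Its second outcome at least doubles the subgroup, so after $\ell$ such steps we have $\Lambda=\Gamma$ and may take $X=\emptyset$.
\end{proof}

To route through a $\Lambda$-clique, we use the unlabeled routing theorem.

\begin{thm}[\cite{GM13}]\label{thm:RSclique}
Let $Z$ be a set of $2p$ vertices in a graph with a clique model of order at least $3p$. Suppose that no separation $(U,W)$ of order less than $2p$ has $Z\subseteq U$ and a branch set in $W\setminus U$. Then every pairing of $Z$ is realized by disjoint paths.
\end{thm}

\begin{lemma}\label{lem:route}
Let $H$ have all its labels in $\Lambda$ and contain a $\Lambda$-clique of order at least $30(z+1)^3$. Let $Z$ be a set of at most $z$ vertices, and let $(U,W)$ be a separation of minimum order with $Z\subseteq U$ and some tree in $W\setminus U$. Then any disjoint pairs of vertices of $U\cap W$ can be joined by a linkage in $H[W]$ with any prescribed labels from $\Lambda$. The linkage can be chosen to avoid the other vertices of $U\cap W$ and some tree in $W\setminus U$.
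\end{lemma}
\begin{proof}
We have $|U\cap W|\le z$, and all trees avoiding $U\cap W$ lie in $W\setminus U$. Keep only these trees, pass to $H[W]$, and delete the unpaired vertices of $U\cap W$. Let $Y$ be the set of paired vertices. We may assume that $y=|Y|>0$. By minimality, no separation of order less than $y$ has $Y$ on one side and a tree strictly on the other.

Choose $(2y-1)(y+1)$ disjoint sets $D_i$, each the union of $y+1$ trees. We claim that the same property holds in some $H-D_i$. Suppose not. Write $\phi_J(S)=|N_J[S]\cup Y|-|S|$, where $N_J[S]$ is the closed neighborhood of $S$ in $J$. This function is submodular. For each $i$ there is a set $S_i$ disjoint from $D_i$ such that $\phi_{H-D_i}(S_i)<y$ and $N[S_i]$ misses a tree outside $D_i$.

The trees are pairwise adjacent, so $N[S_i]$ meets fewer than $y$ trees outside $D_i$. Hence there is a set $I$ of $y+1$ indices such that $N_H[S_i]\cap D_j=\emptyset$ for distinct $i,j\in I$. Let $J=H-\bigcup_{i\in I}D_i$, and let $S^\ell$ consist of the vertices in at least $\ell$ of the sets $S_i$ with $i\in I$. For $\ell\ge2$, the set $S^\ell$ has no neighbor in any $D_i$ with $i\in I$, so $\phi_J(S^\ell)=\phi_H(S^\ell)\ge y$. Submodularity gives the contradiction
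\[
y^2\le\sum_{\ell=1}^{y+1}\phi_J(S^\ell)\le\sum_{i\in I}\phi_J(S_i)\le(y+1)(y-1).
\]

Take $D_i$ as claimed. Delete one of its trees and contract each of the other $y$ to a vertex. These new vertices are adjacent to every remaining tree, so Theorem~\ref{thm:RSclique} applies to them together with $Y$. Join each vertex of $Y$ to its own new vertex by disjoint paths. For each prescribed pair, an edge between the two corresponding trees completes a path, and we choose this edge so that the path has the prescribed label.
\end{proof}

\begin{lemma}\label{lem:noclique}
For every $k$ there is $t$ such that no graph with a vital linkage of at most $k$ paths has a $K_t$ minor.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:clique} with $F(x)=30(2k+2x+1)^3$, and let $B$ be the resulting block. A path meets a block in a subpath or not at all. So the vital linkage meets $B$ in at most $k+|X|$ paths. Let $Z$ be the set of their ends, and take the separation $(U,W)$ of $B$ from Lemma~\ref{lem:route}. The maximal subpaths of the linkage in $B[W]$ have their ends in $U\cap W$ and form a vital linkage of $B[W]$. The lemma gives an equivalent linkage avoiding a tree, a contradiction.
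\end{proof}

\section{Rerouting through a chord diagram}\label{sec:chords}

A \emph{diagram} is a disc with points $1,\dots,2N$, called \emph{ports}, in this order on its boundary. Some ports are \emph{terminals}. They come in ordered pairs, each with a prescribed label. The other ports are perfectly matched by $\Gamma$-labeled edges called \emph{chords}, which we regard as lying outside the disc. A \emph{cap} is a chord joining ports $i$ and $i+1$.

A \emph{solution} is a non-crossing set of disjoint pairs of ports such that, when each pair is joined by an edge labeled $1$, each pair of terminals is joined by a path with its prescribed label. Its \emph{depth} is the largest number of pairwise nested pairs. A \emph{drawing} of a graph in a diagram places the vertices in the disc and represents the edges by internally disjoint curves, made of chords and of curves in the disc. Its \emph{size} is the number of chords used. Labels play no role in drawings.

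\begin{restatable}{thm}{chordTheorem}\label{thm:chords}
Let $M_1,M_2,\dots$ be diagrams, each with a solution, at most $2k$ terminals and no cap. Suppose that, for some $t$ and every $b$, only finitely many of them have a drawing of $K_t$ of size at most $b$. Then there is a constant $d$ such that infinitely many of them have a solution of depth at most $d$.
\end{restatable}

We first collect three standard ways of drawing a clique. Drawings are defined in the same way when the disc is replaced by another surface.

\begin{lemma}\label{lem:draw}
For every $t$ there is $a$ such that $K_t$ can be drawn in a connected compact surface with chords attached to its boundary, provided that one of the following holds.
\begin{enumerate}
\item The Euler genus is at least $a$.
\item There are $a$ boundary circles each carrying two chords whose four ends alternate.
\item There are $a$ boundary circles each carrying an end of a chord whose other end is on none of these circles.
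\end{enumerate}
\end{lemma}
\begin{proof}
The first case is clear. In the others, fill the $a$ circles with discs. Recall that finitely many disjoint discs in the interior of a connected surface can be moved to arbitrary positions by a homeomorphism fixing the boundary. In the second case, draw $K_t$ with crossings and move one disc to each crossing. In the third, join the far ends of $\binom t2$ chords to $t$ points by internally disjoint curves, with $i-1$ curves ending at the $i$th point. For each $j<i$, move the disc of one of these $i-1$ chords next to the $j$th point, and join the chord to that point.
\end{proof}

A \emph{transaction} is a sequence of chords whose first ends increase within one interval, and whose second ends are monotone within a later interval. Its \emph{band} is a rectangle glued to the disc along these intervals, twisted if necessary so that the chords run through it in parallel.

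Suppose that we glue boundedly many bands along disjoint intervals, and apply Lemma~\ref{lem:draw} with boundedly many further chords. There are finitely many such configurations up to homeomorphism. So we can choose the drawing with its vertices in the disc and with at most $b$ curves running along each band, where $b$ is bounded. If each transaction has at least $b$ chords, these curves can be replaced by chords. We obtain a drawing of $K_t$ of bounded size in the diagram.

\chordTheorem*

\begin{proof}
Take $a$ from Lemma~\ref{lem:draw}. A \emph{run} is a maximal transaction whose first ends are consecutive ports, as are its second ends. Two runs can share only a first or last chord. To \emph{trim} a run is to omit these two chords.

\begin{claimth}
There are constants $m$ and $\ell$ such that each diagram has fewer than $m$ runs with more than $\ell$ chords.
\end{claimth}
\begin{claimproof}
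Let $m=30(a+k+1)$, and suppose that the size of the $m$th largest run is unbounded. Trim the $m$ largest runs and glue on their bands. Call a boundary circle of the resulting surface \emph{trivial} if it contains neither a terminal nor the gap between ports $2N$ and $1$, and its ports are matched to each other without crossings.

A trivial circle containing just one side of a band yields a cap. If it contains just two sides, then, as there are no caps, its chords run in parallel between its two intervals. The two bands would then belong to one run. So every trivial circle contains at least three of the $2m$ sides, and there are at most $2m/3$ trivial circles.

The Euler genus and the number of boundary circles sum to $m+1$. Unless one of the first two cases of Lemma~\ref{lem:draw} holds, there are therefore at least $3a$ circles with a chord to another circle. Choose one such chord for each. A digraph of out-degree at most one is $3$-colorable, so $a$ of these circles satisfy the third case. Thus infinitely many diagrams have a drawing of $K_t$ of bounded size, a contradiction.
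\end{claimproof}

Trim the runs with more than $\ell$ chords and call the results \emph{long}. Call all other chords \emph{ordinary}.

\begin{claimth}
There is a constant $c$ such that at most $c$ ordinary chords pass over any gap between consecutive ports.
\end{claimth}
\begin{claimproof}
Otherwise the Erd\H os--Szekeres theorem gives transactions $c_0,\dots,c_q$ with $q$ unbounded, whose chords lie in no run of more than $\ell$ chords. Let $B_i$ be the part of the band between $c_{i-1}$ and $c_i$. If the ports in $B_i$ are matched to each other without crossings, then, as there are no caps, they are matched in parallel. This cannot hold for $\ell$ consecutive values of $i$. So unboundedly many $B_i$ contain two crossing chords or an end of a chord leaving $B_i$.

Give each such $B_i$ an interval of integers as follows. If it contains crossing chords, take $\{i\}$. If it has a chord to $B_j$, take the interval between $i$ and $j$; this chord crosses a chord of the transaction. If it has a chord leaving the band, take $[0,i]$. Either unboundedly many of these intervals are pairwise disjoint, or unboundedly many contain a common integer $i_0$.

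In the first case, choose $a$ disjoint intervals not containing $0$, with unboundedly many chords of the transaction before, between and after them. Glue on the $a+1$ bands of these parts of the transaction. The second case of Lemma~\ref{lem:draw} holds.

In the second case, choose $a$ of the $B_i$ on one side of $i_0$, flanked and separated by $a+1$ unboundedly large parts of the transaction on that same side. Glue on their bands. Each chosen $B_i$ gives a boundary circle, and its chord ends on none of these circles. The third case of Lemma~\ref{lem:draw} holds. In either case we have a contradiction.
\end{claimproof}

We now encode each diagram by words. The \emph{width} of a gap is the number of ordinary chords passing over it. List these chords in the order of their left ends.

Let $x$ be a gap of width $u$, and let $y$ be the next gap of width $u$. Take the right ends of the ordinary chords passing over $x$ but not $y$, and the left ends of those passing over $y$ but not $x$. These two sets have the same size. Fix a non-crossing matching between them, the \emph{bypass} from $x$ to $y$. It gives a bijection from the chords over $x$ to the chords over $y$, where a chord over both is sent to itself. For each pair in the bypass, record the left-to-right label of the chord that it enters. For a chord over both gaps, record $1$. This data is an element of the finite group $\Gamma\wr S_u$, and concatenating bypasses multiplies these elements.

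The \emph{state} of a gap is its width $u$ together with the product of these elements from the first gap of width $u$ up to it. If two gaps have the same state, then the product between them is the identity. That is, the bypasses between them connect the $i$th chord over the first gap to the $i$th chord over the second, and the chords entered on the way have total label $1$.

The \emph{main word} of a diagram has one letter for each terminal, each end of an ordinary chord, and each of the two intervals of each long run. A letter records the states of the gaps on either side, and also the following:
\begin{enumerate}
\item for a terminal, its name and prescribed label;
\item for the left end of an ordinary chord, the label of the chord;
\item for the right end of an ordinary chord, the position of the chord in the list at the preceding gap;
\item for an interval of a long run, the index of the run, which of its intervals this is, and whether the run is twisted.
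\end{enumerate}
Each long run also has its own word, which lists the labels of its chords. Pass to a subsequence in which the letters of the first and fourth kinds agree. The alphabets are finite. By Higman's lemma~\cite{Higman}, there is an index $i$ such that, for infinitely many $j$, every word of $M_i$ is a subsequence of the corresponding word of $M_j$.

For such a $j$ we obtain an order-preserving injection from the ports of $M_i$ to those of $M_j$. It respects terminals, and it maps chords of long runs to chords with the same labels. Consider two consecutive letters of the main word of $M_i$. The gap after the image of the first and the gap before the image of the second have the same state. Insert all the bypasses between these two gaps, and do the same for every pair of consecutive letters. Each ordinary chord of $M_i$ is now represented by a path with the same label between the images of its ends.

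Add the image of a solution of $M_i$. No bypass spans the image of a port, so the result is non-crossing and is a solution of $M_j$. Its depth is at most $c$ plus the number of ports of $M_i$.
\end{proof}

\section{Bounding the tree-width of a vital linkage}\label{sec:vital}

A \emph{bundle} of width $N$ and length $m$ in a vital linkage consists of disjoint subpaths $S_1,\dots,S_N$ and $m$ \emph{rows}. Each row has one rung from $S_j$ to $S_{j+1}$ for every $j<N$. On each $S_j$, suitably directed, the ends of the rungs of a row strictly precede those of the next row. Our goal is to find a large bundle. Reducing to a linkage that passes straight through a grid is also the strategy of Kawarabayashi and Wollan~\cite{KW} in the unlabeled case.

We need some terminology from graph minors. A \emph{rendition} of $G$ in a surface is a finite family of closed discs, the \emph{cells}, which meet only in finitely many boundary points called \emph{nodes}. The nodes are distinct vertices of $G$. Each cell $c$ has a subgraph $G_c$ containing the nodes of $c$. These subgraphs are edge-disjoint, their union is $G$, and two of them share only common nodes. A cell with more than three nodes is a \emph{vortex}. It has \emph{depth} at most $\alpha$ if $G_c$ has no $\alpha+1$ disjoint paths from an interval of its nodes to its other nodes.

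Consider a path between nodes, or a cycle not contained in one cell, which has no edge in a vortex. It has a \emph{track} in the surface, obtained by drawing each subpath between consecutive nodes within its cell. Disjoint paths have disjoint tracks. A wall is \emph{flat} if all its cycles have tracks, and these lie in a vortex-free disc bounded by the track of its perimeter. The \emph{layers} of a wall are the concentric cycles obtained by repeatedly removing the perimeter.

\begin{thm}[\cite{GM16}; in this form, see \cite{KTW}]\label{thm:GMST}
For every $t$ there is $\alpha$ such that, for every $r$, every $K_t$-minor-free graph $G$ of sufficiently large tree-width has a set $A$ of at most $\alpha$ vertices with the following property. The graph $G-A$ has a rendition in a surface of Euler genus at most $\alpha$, with at most $\alpha$ vortices, each of depth at most $\alpha$, and with a flat $r$-wall.
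\end{thm}

\begin{thm}[\cite{GM22}]\label{thm:irrelevant}
For every $q$ there is $h$ such that the following holds. Let $G$ be the union of a plane graph and a graph $K$. Suppose that the plane graph has $h$ disjoint cycles bounding nested discs which contain a vertex $v$ and no vertex of $K$. Then for every linkage of at most $q$ paths with ends in $K$, there is a linkage with the same ends avoiding $v$.
\end{thm}

Theorem~\ref{thm:irrelevant} gives no control over labels. The next lemma shows that many disjoint reroutings can nevertheless be made to cancel.

\begin{lemma}\label{lem:cancel}
For all $k$ and $q$ there is $c$ such that the following holds. A vital linkage $L$ of at most $k$ paths does not contain $c$ pairwise disjoint linkages $L_i$, each of at most $q$ paths, such that every $G[V(L_i)]$ has a linkage $L_i'\ne L_i$ with the same ends as $L_i$.
\end{lemma}
\begin{proof}
Shift so that $L$ is labeled $1$, and order its vertices linearly, one path after another. Let $P_i^a$ be the $a$th path of $L_i$. By Ramsey's theorem we may keep $e=3|\Gamma|$ of the $L_i$ so that they have the same number of paths and the following hold. The path of $L$ containing $P_i^a$, and the label of its replacement in $L_i'$, depend only on $a$. The order of $P_i^a$ and $P_j^b$ depends only on $a$, $b$ and the order of $i$ and $j$.

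Each sequence $P_1^a,\dots,P_e^a$ is then monotone. For $a\ne b$, either one sequence entirely precedes the other, or they are interleaved, with the pairs $\{P_i^a,P_i^b\}$ occurring one after another in monotone order. Being interleaved is an equivalence relation, and its classes occupy disjoint intervals.

Replace all $e$ of the $L_i$ by the $L_i'$. Each class contributes a factor $u^e=1$, for some $u\in\Gamma$, to the label of its path. The new linkage is therefore equivalent to $L$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:bundle}
For every $k$ there is $k'$ such that the following holds for all $N,m\ge2$. If $G$ has a vital linkage of at most $k$ paths and sufficiently large tree-width, then a minor of $G$ has a vital linkage of at most $k'$ paths which contains a bundle of width $N$ and length $m$, and in which every rung joins two different paths.
\end{lemma}
\begin{proof}
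In this proof, \emph{bounded} means bounded in terms of $k$ and $\Gamma$. By Lemma~\ref{lem:noclique}, we can apply Theorem~\ref{thm:GMST} with bounded $\alpha\ge3$ and arbitrarily large $r$. Delete $A$, and shift so that the linkage $L$ is labeled $1$.

A rung with both ends on one path spans a subpath. No path has $|\Gamma|$ edge-disjoint such subpaths: the labels of some consecutive ones among these rungs would have product $1$, giving an equivalent linkage. So fewer than $|\Gamma|$ edges of each path meet all these subpaths. Remove those edges from $L$. By Observation~\ref{obs:vital}, $L$ is still vital. It has a bounded number $k'$ of paths, and every rung joins two different paths.

For each end of $L$, declare a cell containing it to be a vortex. The layers of a suitable subwall give disjoint cycles $C_1,\dots,C_h$, with $h$ as large as we wish, whose tracks bound discs $\Delta_1\supset\dots\supset\Delta_h$ away from all vortices.

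We next make the rendition into a drawing. In a cell that is not a vortex, every vertex that is not a node lies on a subpath of $L$ between two nodes. Contract the interior of that subpath onto one of its two nodes. If some $C_i$ has an edge in the cell, choose a node on $C_i$; this is possible because $C_i$ uses two of the at most three nodes. These cells now contain only their nodes, and their edges can be drawn without crossings. Each $C_i$ becomes a closed walk through its own nodes and the same cells. It contains a cycle surrounding the later ones. After discarding the first and last cycle, we may therefore assume that the $C_i$ are drawn and bound the discs $\Delta_i$. Delete all rungs that are not on these cycles.

Remove a slightly smaller open disc from each vortex, leaving a surface $\Sigma$ with boundary whose Euler characteristic is bounded. Wherever $L$ enters a vortex or ends at a node, extend it by a short curve to the boundary inside the relevant vortex. The part of $L$ in $\Sigma$ is now a family of disjoint curves with ends on the boundary, which we call \emph{arcs}.

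Suppose that an arc, together with an interval $I$ of the boundary, bounds a disc $K$. Let $L_K$ consist of the arcs in $K$ and the subpaths of $L$ through the vortex that have both ends on $I$. By the bound on the depth, at most $2\alpha+4$ subpaths through the vortex lead from $I$ to the rest of its boundary. So $L_K$ has at most $q$ paths, for a bounded $q$. Disjoint discs give disjoint linkages. Fix a bounded even integer $\delta$, large compared with the constant of Theorem~\ref{thm:irrelevant} for this $q$. Call an arc \emph{deep} if it meets $C_\delta$.

\begin{claimth}
Only boundedly many pairwise disjoint discs are cut off by deep arcs.
\end{claimth}
\begin{claimproof}
Let an arc $z$ cut off a disc $K$ and meet $C_i$, where $i\ge2$. Then $z$ crosses $C_{i-1}$, so a rung of $C_{i-1}$ leaves $z$ into $K$. Its other end is on a different arc, which cuts off a smaller disc and meets $C_{i-1}$.

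Starting from a deep arc $z$ and repeating this $\delta/2$ times, we find a vertex $v$ of $C_{\delta/2}$ that is separated from $z$ in $K$ by $\delta/2-1$ arcs. Every curve from $v$ which leaves $K\cap\Delta_1$, and which meets the drawing only in vertices, thus passes through at least $\delta/2-1$ other vertices. Peeling off the faces around $v$ layer by layer gives $\delta/2-2$ disjoint cycles around $v$ within $K\cap\Delta_1$. By Theorem~\ref{thm:irrelevant}, $G[V(L_K)]$ has a linkage with the same ends as $L_K$ that avoids $v$. Now apply Lemma~\ref{lem:cancel}.
\end{claimproof}

Consider the drawing formed by the deep arcs and the rungs of $C_\delta,\dots,C_h$. In this drawing only, stretch each vertex along its arc so that every end of a rung has its own point. Each end of a rung or arc then makes a \emph{corner} in the faces on its two sides. Let $\kappa(F)$ be the number of corners of a face $F$, which is even.

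\begin{claimth}
All but boundedly many faces are discs with four corners.
\end{claimth}
\begin{claimproof}
Cutting along an arc or rung adds one to the total Euler characteristic and creates four corners. Hence
\[
\sum_F\bigl(\chi(F)-\kappa(F)/4\bigr)=\chi(\Sigma).
\]
A positive term comes from a disc with two corners. No rung has both ends on one arc, so such a disc is cut off by a deep arc. By the previous claim, there are boundedly many positive terms. Each negative term is at most $-1/2$, so there are boundedly many of those too. A zero term comes from a disc with four corners, or from an annulus or M\"obius band without corners. The latter would be all of $\Sigma$, which is impossible as there is a deep arc.
\end{claimproof}

As $h$ is large, there is an annulus inside $\Delta_\delta$, spanned by $10Nm$ consecutive cycles, in which every face has four corners. Each such face is bounded by two rungs and two subpaths of $L$, on different paths. The \emph{level} of a face is the number of cycles enclosing it. Neighboring faces differ in level by at most one.

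Start at a point $x_1$ of $L$ in the middle of the annulus. Cross a face to its opposite side, then cross the next face in the same way, and so on, always avoiding ends of rungs. This gives points $x_1,\dots,x_N$ and faces $F_1,\dots,F_{N-1}$, with $F_j$ between $x_j$ and $x_{j+1}$. Consecutive points lie on different paths, and each component of $L$ in the interior of $\Delta_\delta$ separates that disc. So the $x_j$ lie on distinct components.

We move all the points along $L$ in a common direction. Look at the next end of a rung ahead of each point. If the one ahead of $x_1$ is on the side away from $F_1$, move $x_1$ past it. Do the same for $x_N$ and $F_{N-1}$. If neither move is available, then for some $j$ the rung ends ahead of $x_j$ and $x_{j+1}$ are both corners of $F_j$. They belong to the same rung, since $F_j$ has four corners. Move both points past it, and replace $F_j$ by the face on its other side.

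Continue until some $F_j$ leaves the annulus, which must happen because $L$ has no cycle and no end there. The points trace disjoint subpaths $S_1,\dots,S_N$. At all times the levels of the $F_j$ differ by less than $N$, and $F_j$ changes only by crossing a rung from $S_j$ to $S_{j+1}$. Choose $m$ cycles between the initial and final positions, at least $2N$ levels from each other and from these positions. For each chosen cycle, form a row from the first of its rungs crossed by each $F_j$. Each row is completed before the next is begun, and distinct rows lie on disjoint cycles. This is the required bundle.
\end{proof}

We can now prove the unique linkage theorem.

\uniqueLinkage*

\begin{proof}
Suppose that the tree-width is unbounded. For each $N\ge2$, take the linkage $L$ and the bundle of width $N$ and length $3N|\Gamma|^N$ from Lemma~\ref{lem:bundle}. Shift so that $L$ is labeled $1$. Some $3N$ rows have the same sequence of labels. Delete all other rungs and contract edges of $L$, so that these rows form a grid with $N$ columns, each a subpath of $L$. Shift each column as a whole so that every edge of the grid has label $1$.

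Let $M_N$ be the following diagram. Its ports are the top vertices of the grid from left to right, followed by the bottom vertices from right to left. Its chords are the subpaths of $L$ joining two ports outside the grid. The other ports are terminals, paired and labeled as they are by $L$. The columns give a solution of depth $N$. Neighboring columns lie on different paths, so there is no cap.

For fixed $b$ and large $N$, a drawing of $K_t$ of size $b$ in $M_N$ would give a $K_t$ minor. Indeed, its part in the disc is a plane graph of bounded size attached to at most $2b$ ports, and the grid contains it as a minor rooted at those ports. By Lemma~\ref{lem:noclique}, the diagrams therefore satisfy the hypotheses of Theorem~\ref{thm:chords}.

So some $M_N$ has a solution of depth less than $N$. Any non-crossing set of pairs of ports is realized by disjoint paths in the grid: use $N$ rows for the pairs at the top, $N$ for the pairs at the bottom, and the middle $N$ for the others. These paths have label $1$. We obtain a linkage equivalent to $L$ that does not contain all the columns, a contradiction.
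\end{proof}

\section{Finding the paths}\label{sec:algorithm}

We use Theorem~\ref{thm:vital} in the following form.

\begin{lemma}\label{lem:few}
For every $p$ there is $w$ such that the following holds. Let $\mathcal C$ be a family of disjoint cycles in a $\Gamma$-labeled graph. Every linkage of at most $p$ paths is equivalent to a linkage $L$ which has no $w$ disjoint subpaths that all meet the same $w$ cycles of $\mathcal C$.
\end{lemma}
\begin{proof}
Choose $L$ with as few edges outside the cycles as possible, and shift so that it is labeled $1$. Let $H$ be the union of $L$ with the cycles that it meets. Contract the edges common to $L$ and the cycles, and suppress the vertices not on $L$, multiplying labels. A linkage equivalent to the image of $L$ lifts to a linkage equivalent to $L$. By minimality it contains every uncontracted edge of $L$, and so it equals the image of $L$. Thus that image is vital.

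The contracted subgraphs are paths whose internal vertices have degree two in $H$. So $H$ has tree-width at most $2f(\Gamma,p)+3$. On the other hand, $w$ disjoint paths all meeting $w$ disjoint cycles give a bramble of order $w$, and hence tree-width at least $w-1$.
\end{proof}

\subsection{Graphs without a large clique minor}

Let $D$ be a subwall of a flat wall. We write $G_D$ for the union of the subgraphs $G_c$ over the cells that lie inside the track of the perimeter of $D$ or contain an edge of that perimeter. These cells have at most three nodes. It follows that $G_D$ lies strictly inside the second layer surrounding $D$, and that each layer separates the vertices inside it from those outside it. Distances in a wall are measured in bricks.

\begin{thm}[\cite{GM13}; in this form, see \cite{SST}]\label{thm:flat}
For every $t$ there is $\alpha$, and for every $r$ there is $\beta$, such that the following holds. Given a $K_t$-minor-free graph $G$ of tree-width greater than $\beta$, one can find in polynomial time a set $A$ of at most $\alpha$ vertices, a rendition of $G-A$ in the sphere with at most one vortex, and a flat $r$-wall $W_0$ such that $G_{W_0}$ has tree-width at most $\beta$.
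\end{thm}

The proof of the next lemma follows the pattern of the irrelevant vertex argument in~\cite{GM13}, with paths moved onto fixed rails as in~\cite{GST}. The new point is the correction of labels at the end.

\begin{lemma}\label{lem:minorfree}
For all $k$ and $t$, the existence of a solution to the $(\Gamma,k)$-disjoint paths problem can be decided in polynomial time on $K_t$-minor-free graphs.
\end{lemma}
\begin{proof}
The problem can be expressed in monadic second-order logic, by coloring the vertices of each path with the labels of its initial segments. So Courcelle's theorem~\cite{Courcelle} solves it when the tree-width is bounded. It is enough to find, when the tree-width is large, a vertex whose deletion does not change the answer.

Apply Theorem~\ref{thm:flat}. Pass to a large subwall $W$, away from the perimeter, such that $G_W$ contains no terminal, and add the terminals to $A$. Deleting $A$ from a solution leaves a linkage of at most $p=\alpha+2k$ paths. Take $w$ from Lemma~\ref{lem:few}, and let $h=(w+2)^2$.

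A \emph{collar} is a sequence $C_1,\dots,C_h$ of consecutive layers of a subwall, numbered either inwards or outwards. Its \emph{rails} are the parts of the middle $w$ vertical paths that cross its top, continued three layers beyond $C_h$. Their last vertices are its \emph{roots}. For a subwall $D$ large enough to have one, its \emph{own collar} consists of its $h$ outermost layers, numbered outwards.

Any $2p$ vertices can be enclosed in subwalls of bounded height, pairwise at distance at least $10$, so that each vertex lies strictly inside the first cycle of the own collar of one of them. To see this, start with one subwall for each vertex, and repeatedly merge two that are too close. Let $\rho$ bound the resulting heights, and call subwalls of height at most $\rho$ \emph{small}.

For a small subwall $D$, let $G_D^+$ consist of $G_D$, the rails of its own collar, the set $A$, and the edges from $A$ to $G_D$. Consider systems of paths in $G_D^+$ that are internally disjoint from each other, from $A$ and from the roots, and that end in $A$ or at roots, with at most two paths ending at any vertex. The \emph{type} of $D$ records which lists of ends and labels occur in such systems. There are boundedly many types, and they can be computed because $G_D^+$ has bounded tree-width.

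For a subwall $D$, let $B_D$ be the block of $G_D$ containing $D$. We can assume that, for some $r\ge\rho$ and some subgroup $\Lambda$, the height of $W$ is as large as we wish in terms of $r$, and
\begin{enumerate}
\item all labels of $B_W$ lie in $\Lambda$;
\item every $r$-subwall $D$ of $W$ has $\eta(B_D)=|\Lambda|$;
\item every type of a small subwall of $W$ occurs within every $r$-subwall of $W$.
\end{enumerate}
Indeed, shift so that the labels of $B_W$ generate a subgroup of order $\eta(B_W)$. If an $r$-subwall violates the second condition, replace $W$ by it and shift again. If it violates only the third, replace $W$ by it without shifting. Each step decreases $\eta(B_W)$, or preserves it and decreases the number of types. So there are boundedly many steps, and the successive heights can be fixed in advance.

We claim that a central vertex $v$ of $W$ can be deleted. Take a solution, and let $L$ be the linkage obtained from it by deleting $A$. Among the outer quarter of the layers of $W$, choose an \emph{outer collar}, numbered inwards, at distance at least $\rho+10$ from all ends of $L$. Enclose the ends inside it in small subwalls $D_1,\dots,D_q$ as above. Apply Lemma~\ref{lem:few} to the cycles of the outer collar and of the own collars of the $D_i$.

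The region between the first cycles of these collars contains no end of $L$. An \emph{excursion} is a subpath of $L$ with both ends on first cycles whose interior is nonempty and lies strictly within this region.

Fix one collar $C_1,\dots,C_h$. Each end on $C_1$ of an excursion that reaches $C_{w+2}$ gives a subpath from $C_2$ to $C_{w+1}$, and these subpaths are disjoint. So there are fewer than $w$ such ends. Hence there is an index $\delta\ge w+2$, with $\delta+w<h$, such that every excursion starting on $C_1$ either misses $C_\delta$ or reaches $C_{\delta+w}$. Call the latter \emph{long}. An excursion between different collars is long for both. From each long excursion keep only its two \emph{stubs}, which run from its ends to the first vertex on the relevant cycle $C_\delta$. Keep the rest of the solution as it is.

The stubs of a collar can be joined to its roots by disjoint \emph{connectors} which avoid everything else that we have kept. For this, use the cycles $C_\delta,\dots,C_{\delta+w-1}$, the rails from $C_\delta$ onwards, and the discarded continuations of the stubs up to $C_{\delta+w-1}$. A vertex set smaller than the number of stubs misses one continuation, one cycle and one rail. So Menger's theorem gives the connectors.

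The long excursions define a pairing of the roots in use. They have disjoint tracks between the first cycles, and the stubs with their connectors have disjoint tracks from the same points to the roots. So the pairing can be drawn by disjoint curves in the region beyond the roots, which is a disc with $q$ holes. Each discarded path and each connector is a path of $G_W$ between two vertices of $W$. It lies in $B_W$ and has label in $\Lambda$. We therefore recover a solution if we join the paired roots by disjoint paths with certain prescribed labels from $\Lambda$. Moreover, the part of the solution retained in $G_{D_i}^+$, including its connectors, can be replaced by a system with the same ends and labels in any small subwall of the same type.

Mark $|\Gamma|$ points on each curve. Up to homeomorphism there are boundedly many such pictures, and each can be drawn in a grid of bounded size. As $W$ is large in terms of $r$, we can reproduce the picture in the part of $W$ beyond the roots of the outer collar, away from $v$. The holes and marked points become $r$-subwalls that are far apart. The curves become disjoint paths of the wall, each passing once through the subwall of each of its marked points and keeping away from those of the other curves. Within the $i$th hole, choose a small subwall of the same type as $D_i$, and lead the paths to its roots.

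It remains to correct the label of each of these paths. Divide the path into $|\Gamma|$ consecutive subpaths, one for each marked subwall. Consider one such subpath $P$ with its subwall $D$, and let $S$ be the set of labels of the paths in $P\cup G_D$ between the ends of $P$. By the first condition, $S\subseteq\Lambda$. Close $P$ into a cycle of label $1$ through a new vertex, whose edge to the start of $P$ has label $1$. The block containing this cycle includes $B_D$. By Lemma~\ref{lem:ear} and the second condition, $SS^{-1}$ generates $\Lambda$.

If a nonempty set $Y\subseteq\Lambda$ satisfies $|YS|=|Y|$, then $Yss'^{-1}=Y$ for all $s,s'\in S$, and so $Y=\Lambda$. Thus each subpath strictly enlarges the set of available labels until that set is $\Lambda$. We can therefore give every path its prescribed label, and we obtain a solution avoiding $v$.
\end{proof}

\subsection{Graphs with a large clique minor}

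A graph is \emph{$(s,c)$-unbreakable} if every separation $(U,W)$ of order at most $c$ has $|U\setminus W|\le s$ or $|W\setminus U|\le s$. As in~\cite{Huynh26}, we use the following reduction.

\begin{thm}[\cite{LRSZ}]\label{thm:LRSZ}
For every monadic second-order property of graphs with finitely many distinguished vertices and vertex sets, and every $c$, there is $s$ such that the following holds. If the property can be decided on $(s,c)$-unbreakable $n$-vertex graphs in time $O(n^d)$, where $d>4$, then it can be decided on all graphs in time $O(n^d)$.
\end{thm}

We finish with the proof of the main theorem.

\mainAlgorithm*

\begin{proof}
It suffices to decide whether a solution exists, as the paths can then be found by deleting edges one at a time. We encode labels by vertex colors. Use the colors $\Gamma\cup\{*\}$, give an edge from color $*$ to color $g$ the label $g$, and label all remaining edges $1$. After subdividing every edge twice, every instance has this form. The problem is then a monadic second-order property, and each colored graph is an instance on the same underlying graph.

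Take $t_0$ and $c_0$ from Theorem~\ref{thm:clique} with $F(x)=30(4x+8k+1)^3$. Put $c=5(c_0+2k)+1$, take $s$ from Theorem~\ref{thm:LRSZ}, and put $t=t_0+s+c+2k+1$. We may assume that $G$ is $(s,c)$-unbreakable. Search for a model of $K_t$ using~\cite{GM13}. If there is none, apply Lemma~\ref{lem:minorfree}.

Otherwise delete the terminals and apply Theorem~\ref{thm:clique} to $t_0$ branch sets that avoid them. Let $X$ be the union of the resulting set with the terminals, let $p=|X|$, and let $B$ be the block of the $\Lambda$-clique in $G-X$. Suppose that a separation of $G$ of order at most $c$ has a tree of the clique strictly on one side. Then more than $s$ branch sets of the model lie on that side too, so at most $s$ vertices lie strictly on the other.

For $b\in V(B)$, let $H_b$ consist of $b$ and the components of $G-X-V(B)$ adjacent to $b$. Let $H_0$ consist of the remaining components. By the preceding remark, each of these sets has at most $s+1$ vertices. Let $G_b$ be $G[H_b\cup X]$ without the edges inside $X$, and let $G_0=G[H_0\cup X]$. The edges of $G$ are partitioned among $B$, $G_0$ and the graphs $G_b$.

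A solution splits at $X$ into at most $p$ paths, each meeting $B$ in at most one subpath. So it uses edges of at most $2p$ graphs $G_b$. In each of them it is a system of paths with ends in $X\cup\{b\}$. The \emph{pattern} of this system records its ends and labels, with $b$ treated as a symbol. In $B$, the solution is a linkage whose ends are the vertices $b$ of degree one in their patterns. We try all of the boundedly many ways to choose patterns $\pi_1,\dots,\pi_q$ with $q\le2p$, a pattern for $G_0$, and a pairing with labels for $B$, that would combine into a solution. The pattern for $G_0$ is checked directly.

Color $V(B)$ with $1,\dots,q$, trying all colorings in a perfect hash family~\cite{NSS} and all permutations of the colors. For one of these colorings, the vertex with pattern $\pi_i$ has color $i$ for every $i$. Let $S_i$ be the set of vertices $b$ of color $i$ such that $G_b$ realizes $\pi_i$. There are three cases, according to the degree of $b$ in $\pi_i$.
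\begin{enumerate}
\item For degree zero, we only require $S_i\ne\emptyset$.
\item For degree one, we add a new terminal adjacent to all of $S_i$. These terminals inherit the chosen pairing and labels.
\item For degree two, we add two new terminals adjacent to all of $S_i$, and ask for a path of label $1$ between them. This reserves a vertex of $S_i$.
\end{enumerate}
All new edges have label $1$. We are left with a linkage problem in a graph $B^+$ with labels in $\Lambda$ and a set $Z$ of at most $4p$ terminals.

Using maximum flows, find the separation $(U,W)$ of $B^+$ from Lemma~\ref{lem:route}. By that lemma, the answer does not change if we delete $W\setminus U$ and join every two vertices of $U\cap W$ by edges with all labels in $\Lambda$. Here consecutive new edges on a path can be merged into one.

The union of the sets $H_b$ over $b\in U\setminus(W\cup Z)$ is separated in $G$ from a tree of the clique by vertices of $X\cup(U\cap W)$, of which there are at most $5p\le c$. This union therefore has at most $s$ vertices. So the remaining instance has bounded size, and we solve it directly. Every step runs in polynomial time with an absolute exponent, and Theorem~\ref{thm:LRSZ} completes the proof.
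\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minor}]
A minimal subgraph containing $H$ as a minor is a subdivision of a graph whose size is bounded in terms of $H$. Try all choices of its branch vertices, of the edges incident with them, and of the labels of the paths between them, and apply Theorem~\ref{thm:main}.

For immersions, replace each vertex by a clique on the ends of its incident edges, with all new edges labeled $1$. Edge-disjoint trails then correspond to disjoint paths with the same labels. Try all choices of the branch vertices, of the shifts at them, and of the first and last edge of each trail, and apply Theorem~\ref{thm:main} again.
\end{proof}

\section*{Declaration of AI use}

The proofs and the text of this paper were produced by an AI system.

\end{document}
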